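\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\LLb}{\overline{\mathscr{L}}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Complex Frobenius Theorem Without Constant Rank}
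\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nirenberg's Complex Frobenius Theorem gives a full set of first integrals for a formally
integrable structure $\LL$, provided $\LL+\LLb$ is an involutive sub-bundle. We remove the
hypothesis that $\LL+\LLb$ has constant rank. It suffices that the brackets of sections of $\LL$
with sections of $\LLb$ be combinations of such sections with bounded coefficients. No
regularity is lost: if the structure is Lipschitz, $W^{k,\infty}$, or smooth, then so are the first
integrals, and the Poincar\'e lemma holds in every degree in the same class. The regularity cannot
be improved, and the theorem becomes false if the linear bound on the brackets is replaced by
any weaker modulus of continuity. The proof combines weighted $L^2$ estimates with the scaling maps
of sub-Riemannian geometry.
\end{abstract}

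\section{Introduction}
Fix $k\in\{1,2,\ldots\}\cup\{\infty\}$, and let $\LL\subseteq \C TM$ be a formally integrable
structure of rank $n$ and class $W^{k,\infty}$ on a smooth manifold $M$ of dimension $N$. Thus $k=1$
means Lipschitz and $k=\infty$ means smooth; the definitions are in Sections \ref{S:spaces} and
\ref{S:bundles}. Borrowing a term from the theory of a single operator, we call $\LL$
\emph{principally normal} if near each point there are a frame $L_1,\ldots,L_n$ for $\LL$ and a
constant $C$ such that, almost everywhere,
\begin{equation}\label{E:normal}
 |\ip{\xi}{[L_j,\Lb_l]}|\le C\sum_{i=1}^n|\ip{\xi}{L_i}|
 \qquad\text{for all real covectors $\xi$ and all $j,l$.}
\end{equation}
Equivalently, $[L_j,\Lb_l]$ is a combination of the $L_i$ and $\Lb_i$ with bounded
coefficients. The dimension of $\LL_\zeta+\LLb_\zeta$ may vary with $\zeta\in M$.
Our main result is the following.

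\begin{thm}\label{T:main}
Suppose $\LL$ is principally normal, and let $\zeta\in M$.
\begin{enumerate}[(i)]
\item $\LL$ is locally integrable: on a neighborhood of $\zeta$ there are $W^{k,\infty}$ functions
$Z_1,\ldots,Z_{N-n}$, annihilated by every section of $\LL$, such that
$|dZ_1\wedge\cdots\wedge dZ_{N-n}|$ is bounded away from zero almost everywhere.
\item Let $1\le q\le n$. If $f$ is a $W^{k,\infty}$ section of $\Lambda^q\LL^*$ near $\zeta$ and
$d'f=0$, then $f=d'U$ near $\zeta$ for some $W^{k,\infty}$ section $U$ of $\Lambda^{q-1}\LL^*$.
\end{enumerate}
\end{thm}

For a quantitative version, see Theorem \ref{T:tech}. The regularity in (i) cannot be improved
(Remark \ref{R:nogain}). Neither can the hypothesis, in the following sense.

\begin{thm}\label{T:sharp}
Let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\omega(s)/s\to\infty$ as $s\to0^+$.
There is a smooth formally integrable structure near $0\in\R^3$, with frame $L_1,L_2$, such that
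\[
 |\ip{\xi}{[L_j,\Lb_l]}|\le C\,\omega\big(|\ip{\xi}{L_1}|+|\ip{\xi}{L_2}|\big),\qquad \xi\in\R^3,\ |\xi|=1,
\]
and such that every $C^1$ solution of $L_1u=L_2u=0$ near $0$ has $du(0)=0$.
\end{thm}

When $\LL+\LLb$ has constant rank, \eqref{E:normal} says exactly that it is involutive. In that case
and for $k=\infty$, Theorem \ref{T:main}(i) is Nirenberg's theorem \cite{Nir}, which contains the
theorems of Frobenius and of Newlander and Nirenberg \cite{NN}. Finite regularity at constant rank
was studied by Hill and Taylor \cite{HT} and by Gong \cite{Gong}. Sharp results in Zygmund spaces are
due to Street \cite{Str} for elliptic structures, and to Yao \cite{Yao} in general. The usual
way to handle a non-elliptic structure is to straighten the foliation tangent to $\LL+\LLb$, and
then to solve an elliptic problem with parameters. If the rank varies, the leaves have different
dimensions, and there is no space of parameters. We work instead on a Euclidean ball, and never
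construct the leaves.

Sections \ref{S:spaces} and \ref{S:bundles} fix the function spaces and the terminology for
bundles. Section \ref{S:tech} contains the main technical result, which solves $d'U=f$ with uniform
estimates. Theorem \ref{T:main} is deduced from it in Section \ref{S:proof}, and
Theorem \ref{T:sharp} is proved in Section \ref{S:sharp}. The scaling maps we need are built in the
appendix.

\subsection{Further Comments}
The closest earlier work is that of H\"ormander \cite{Hor}. He considered the condition
\begin{equation}\label{E:hor}
 [L_j,\Lb_l]=\sum_i\big(b_{jl}^iL_i+c_{jl}^i\Lb_i\big)
\end{equation}
with regular coefficients $b,c$ and no hypothesis on the rank of $\LL+\LLb$, and proved $L^2$
existence theorems for the inhomogeneous equations. Ji, Yao, and Yu \cite{JYY} extended this theory
to all degrees, for smooth $b,c$, and deduced local solvability results for $d'$, both in $L^2$ and
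for smooth germs. Our Lemma \ref{L:basic} is a version of H\"ormander's estimate, and
Theorem \ref{T:main}(ii) with $k=\infty$ overlaps with \cite{JYY} when $b,c$ are smooth. To our
knowledge, Theorem \ref{T:main}(i) is new at variable rank even when all the data are smooth. So are
the estimates without loss, the passage to bounded $b,c$, and Theorem \ref{T:sharp}.
At variable rank, boundedness of $b,c$ is a weaker requirement than smoothness, even for smooth $\LL$.

The case $k=1$ bears on a point raised in \cite[Section 1.1]{Str}: for general structures, the results
of \cite{HT} assume the existence of certain commuting vector fields. Theorem \ref{T:main} gives
Lipschitz first integrals for Lipschitz structures with no such assumption. We do not treat
fractional orders of regularity.

For a single vector field in the plane, local integrability follows from condition (P) of
Nirenberg and Treves \cite{NT}; see \cite[Chapter IV]{BCH}. Condition (P) is weaker than
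\eqref{E:normal}, so Theorem \ref{T:main} does not contain that result. Indeed, for
$\partial_t+ib\,\partial_x$ the bound in Theorem \ref{T:sharp} gives $|\partial_tb|\le C\omega(|b|)$,
which implies (P) for any Osgood modulus $\omega$. The sharp threshold in Theorem \ref{T:sharp} is
thus a feature of systems.

Several of our tools are borrowed. Gaining derivatives by enlarging the weight is an idea of Kohn
\cite{Kohn}, and elliptic regularization is from Kohn and Nirenberg \cite{KN}. The scaling maps go back
to Nagel, Stein, and Wainger \cite{NSW}, and we follow the later treatments in \cite{TW,Str11,SS,MM}.
Their use for complex vector fields is suggested by Street's sub-Hermitian geometry \cite{Str,StrH}.
The obstruction in Theorem \ref{T:sharp} is the one in Nirenberg's planar example \cite{NirL}.

\subsection{A Motivating Consequence}
Condition \eqref{E:normal} forces the Levi form of $\LL$ to vanish. Nevertheless,
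Theorem \ref{T:main} applies to structures with nonzero Levi form when their symmetries dominate it.

\begin{cor}\label{C:sym}
Let $\LL$ be a smooth formally integrable structure with frame $L_1,\ldots,L_n$ near $\zeta$. The
following are equivalent.
\begin{enumerate}[(i)]
\item $\LL$ has $N-n$ smooth first integrals with independent differentials near $\zeta$.
\item Near $\zeta$ there is a finite dimensional complex Lie algebra of smooth complex vector
fields, with basis $T_1,\ldots,T_d$, such that each $[T_a,L_j]$ is a section of $\LL$ and
\[
 |\ip{\xi}{[S,\overline{S'}]}|\le C\Big(\sum_j|\ip{\xi}{L_j}|+\sum_a|\ip{\xi}{T_a}|\Big)
\]
for all real $\xi$ and all $S,S'\in\{L_1,\ldots,L_n,T_1,\ldots,T_d\}$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (ii). Let $G$ be a complex Lie group with this Lie algebra, and let $R_a$ be the
holomorphic invariant vector field corresponding to $T_a$. On $M\times G$ the vector fields $L_j$,
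$T_a+R_a$, $\overline{R}_a$ span a formally integrable structure of corank $N-n$. For a real covector
$(\xi,\xi')$, the absolute values of their symbols control $|\xi'|$, hence also each
$|\ip{\xi}{T_a}|$. So this structure is principally normal, and Theorem \ref{T:main} gives first
integrals. Their restrictions to $M\times\{e\}$ are first integrals of $\LL$. They remain independent,
because a covector which annihilates $TM$, $T_a+R_a$, and $\overline{R}_a$ is zero.

Assume (i). Complete $dZ_1,\ldots,dZ_{N-n}$ to a coframe of exact forms. The dual frame commutes and
contains a frame for $\LL$. Its remaining members can serve as the $T_a$.
\end{proof}

If the $T_a$ are real, the inequality is needed only for $S,S'\in\{L_1,\ldots,L_n\}$. It is automatic
when the $T_a$ are transversal, meaning that they span $\C TM$ together with $\LL+\LLb$. The
transversal case goes back to Baouendi, Rothschild, and Treves \cite{BRT}; see also \cite{BR,Jac}. In
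Corollary \ref{C:sym} the symmetries may vanish or fail to be transversal.

\section{Function Spaces}\label{S:spaces}
We write $B(R)\subset\R^N$ for the open ball of radius $R$ about $0$, and $B:=B(1)$. Points of $\R^N$
are denoted by $y$, and $\partial_i=\partial/\partial y_i$. As usual, $H^k$ and $W^{k,\infty}$ consist of
functions whose derivatives of order at most $k$ lie in $L^2$ and $L^\infty$, respectively. On a
manifold these conditions are understood locally, and $W^{\infty,\infty}$ means $C^\infty$.
Without a subscript, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(B)$. We write
$|E|$ for Lebesgue measure and $\avg_E$ for the mean over $E$.

A first order operator with Lipschitz coefficients maps $L^2_\loc$ continuously to $H^{-1}_\loc$.
Identities between such operators are checked on smooth functions and extended by continuity. For
example, if $X,Y$ are Lipschitz vector fields and $v\in H^1_\loc$, then $XYv-YXv=[X,Y]v$, where
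$[X,Y]$ is the bracket computed almost everywhere.

\section{Bundles}\label{S:bundles}
A $W^{k,\infty}$ sub-bundle $\LL\subseteq\C TM$ of rank $n$ is one which locally has a frame of $n$
complex $W^{k,\infty}$ vector fields. It is a \emph{formally integrable structure} if the brackets of
these vector fields lie in $\LL$ almost everywhere. A \emph{first integral} is a function annihilated
by $\LL$. Since $|\ip{\xi}{\Lb}|=|\ip{\xi}{L}|$ for real $\xi$, the Leibniz rule shows that
\eqref{E:normal} does not depend on the frame, apart from the value of $C$.

\begin{lemma}\label{L:frame}
Given $\zeta\in M$, there are smooth coordinates centered at $\zeta$ in which $\LL$ has a frame
\begin{equation}\label{E:frame}
 L_j=\partial_j+\sum_{i>n}a_j^i\,\partial_i,\qquad 1\le j\le n,
\end{equation}
with $a_j^i\in W^{k,\infty}$ and $|a_j^i(0)|\le1$. These vector fields commute.
\end{lemma}

\begin{proof}
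Take any coordinates and any frame. Reorder the coordinates so that the first $n\times n$ minor of the
frame has the largest absolute value at $0$, and multiply the frame by the inverse of that block.
Cramer's rule gives $|a_j^i(0)|\le1$. The bracket $[L_j,L_l]$ lies in $\LL$ and its first $n$
components vanish, so it is zero.
\end{proof}

The frame \eqref{E:frame} identifies sections of $\Lambda^q\LL^*$ with functions taking values in
$\Lambda^q:=\Lambda^q\C^n$. Let $e_j$ be exterior multiplication by the $j$th basis vector and let
$\iota_j$ be its adjoint, so that $\iota_le_j+e_j\iota_l=\delta_{jl}$. The differential of the complex
associated to $\LL$ (see \cite{BCH}) is then
\[
 d'=\sum_je_jL_j .
\]

\section{The Main Technical Result}\label{S:tech}
Let $\gamma\in(0,1]$. Throughout this section $L_1,\ldots,L_n$ are Lipschitz vector fields on $B(2)$ of
the form \eqref{E:frame}, and almost everywhere:
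\begin{enumerate}[(I)]
\item $[L_j,L_l]=0$;
\item $|\nabla a_j^i|\le\gamma$, and also $|a_j^i(0)|\le1$;
\item $|\ip{\xi}{[L_j,\Lb_l]}|\le\gamma\sum_i|\ip{\xi}{L_i}|$ for all $\xi\in\R^N$.
\end{enumerate}
In this section $k\ge1$ is a finite integer.

\begin{defn}
A constant is \emph{$0$-admissible} if it depends only on $N$. It is \emph{$k$-admissible} if it depends
only on $N$, $k$, and an upper bound for the norms $\|a_j^i\|_{W^{k,\infty}(B(2))}$. We write
$\lesssim$ and $\lesssim_k$ for inequalities up to such constants, and $O(\cdot)$ refers to $\lesssim$,
except where another convention is announced.
\end{defn}

\begin{thm}\label{T:tech}
There is a $0$-admissible choice of $\gamma$ for which the following hold. Let $1\le q\le n$ and let
$f:B\to\Lambda^q$ satisfy $d'f=0$.
\begin{enumerate}[(i)]
\item If $a_j^i\in W^{k,\infty}(B(2))$ and $f\in W^{k,\infty}(B)$, then $d'U=f$ has a solution on $B(1/2)$
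with
\[
 \|U\|_{W^{k,\infty}(B(1/2))}\lesssim_k\|f\|_{W^{k,\infty}(B)}.
\]
\item If $a_j^i\in C^\infty(\overline{B(2)})$ and $f\in C^\infty(\overline B)$, then $d'U=f$ has a smooth
solution on $B(1/2)$ with
\[
 \|U\|_{H^k(B(1/2))}\lesssim_{k+1}\|f\|_{H^k(B)}.
\]
\end{enumerate}
\end{thm}

The proof has four parts.
\begin{itemize}
\item Section \ref{S:basic} gives an $L^2$ estimate with a weight that blows up at $\partial B$. The
blow-up is fast enough to absorb commutators with derivatives in \emph{every} direction. This matters
because $\partial B$ may be characteristic.
\item Section \ref{S:sobolev} produces one solution which satisfies Sobolev estimates for a large family
of further weights. These weights vary slowly along $\LL+\LLb$ and arbitrarily across it.
\item Section \ref{S:smooth} proves (ii) by approximation.
\item Section \ref{S:bounded} proves (i). We concentrate the weights on thin sub-Riemannian balls, on
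which the system is uniformly elliptic after scaling.
\end{itemize}

\subsection{The basic estimate}\label{S:basic}
Let $\lambda\ge1$. On $B$ set
\[
 \rho=|y|^2,\qquad \sigma=1-\rho,\qquad \varphi=\lambda/\sigma,\qquad \tau=\lambda/\sigma^2,
\]
so that $\nabla\varphi=2\tau y$ and $\nabla\tau=4\tau y/\sigma$. Define
\begin{gather*}
 D_j=e^{-\varphi}L_je^{\varphi}=L_j+(L_j\varphi),\qquad
 E_j=-e^{\varphi}\Lb_je^{-\varphi}=-\Lb_j+(\Lb_j\varphi),\\
 \dd=\sum_je_jD_j,\qquad \dd^\dagger=\sum_j\iota_jE_j,\qquad \DD=\dd+\dd^\dagger .
\end{gather*}
By (I), $\dd^2=(\dd^\dagger)^2=0$ on $H^1_\loc$, so $\DD^2$ preserves degree. With
$d_j=\dv L_j=O(\gamma)$, the formal adjoints are $D_j^*=E_j-\overline{d_j}$ and $E_j^*=D_j+d_j$.
In particular, $\dd^*-\dd^\dagger$ and $\DD^*-\DD$ are multiplications by matrices of size $O(\gamma)$.

\begin{lemma}\label{L:basic}
There is a $0$-admissible choice of $\gamma$ such that for all $\lambda\ge1$, all $q\ge1$, and all
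compactly supported $v\in H^1(B;\Lambda^q)$,
\begin{equation}\label{E:basic}
 \lambda^{1/2}\|\sigma^{-1}v\|\le\|\DD v\|.
\end{equation}
\end{lemma}

\begin{proof}
We may take $v$ smooth. Write $Dg=(D_jg)_j$ and $Eg=(E_jg)_j$. For $g,g'\in C_c^\infty(B)$ put
\[
 I_{jl}(g,g'):=(E_lg,E_jg')-(D_jg,D_lg')
 =\big(([D_j,E_l]+d_jE_l+\overline{d_l}D_j)g,\,g'\big).
\]
Here $[D_j,E_l]=G_{jl}-[L_j,\Lb_l]$, where
\[
 G_{jl}=L_j\Lb_l\varphi+\Lb_lL_j\varphi
 =\tau\big(4\Gamma_{jl}+O(\gamma)\big)+4\tau\sigma^{-1}(L_j\rho)(\Lb_l\rho)
\]
and $\Gamma$ is the Gram matrix of the coefficient vectors of the $L_j$. By \eqref{E:frame},
$\Gamma\ge I$. So for small $\gamma$ the Hermitian matrix $G$ satisfies
$3\tau I\le G\lesssim\tau\sigma^{-1}I$. Applying (III) to the differentials of
$\operatorname{Re}g$ and $\operatorname{Im}g$ gives
\[
 |[L_j,\Lb_l]g|\le\gamma\sum_i(|L_ig|+|\Lb_ig|)\lesssim\gamma\big(|Dg|+|Eg|+\tau|g|\big).
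\]
Therefore
\begin{equation}\label{E:I}
 |I_{jl}(g,g')-(G_{jl}g,g')|\lesssim\gamma\int\big(|Dg|+|Eg|+\tau|g|\big)|g'|.
\end{equation}

Take $j=l$ and $g=g'$ in \eqref{E:I} and sum over $j$. After absorbing the term containing $Eg$, we get
$\|Eg\|^2\lesssim\|Dg\|^2+\int\tau\sigma^{-1}|g|^2$. Apply this to the components of $\sigma^{1/2}v$.
Since $|\nabla\sigma^{1/2}|\le\sigma^{-1/2}\le\tau^{1/2}$, it follows that
\begin{equation}\label{E:E}
 \|\sigma^{1/2}Ev\|\lesssim\|Dv\|+\|\tau^{1/2}v\|.
\end{equation}

The forms $\dd v$ and $\dd^\dagger v$ have different degrees, so the anticommutation relations give
\[
 \|\DD v\|^2=\|Dv\|^2+\sum_{j,l}I_{jl}(\iota_lv,\iota_jv).
\]
We have $\sum_j|\iota_jv|^2=q|v|^2$. Also, by \eqref{E:E},
\[
 \int|Ev||v|\le\|\sigma^{1/2}Ev\|\,\|\tau^{1/2}v\|\lesssim\|Dv\|^2+\|\tau^{1/2}v\|^2.
\]
Hence \eqref{E:I} yields
\[
 \|\DD v\|^2\ge\|Dv\|^2+3\|\tau^{1/2}v\|^2-C\gamma\big(\|Dv\|^2+\|\tau^{1/2}v\|^2\big)
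\]
with $C$ $0$-admissible. Choose $\gamma$ with $C\gamma\le1$.
\end{proof}

From now on $\gamma$ is fixed as in Lemma \ref{L:basic}.

\subsection{Weighted Sobolev estimates}\label{S:sobolev}
\begin{defn}
For $A\ge1$, an \emph{$A$-weight} is a Lipschitz function $\eta:\overline B\to(0,\infty)$ with
$|L_j\eta|\le A\eta$ almost everywhere, for all $j$.
\end{defn}

No bound is imposed on the Lipschitz constant of $\eta$. Set $\DD_0=\sum_j(e_jL_j-\iota_j\Lb_j)$. At a real
covector $\xi$, its symbol is Hermitian and has square $\sum_j|\ip{\xi}{L_j}|^2I$.

\begin{prop}\label{P:sobolev}
Let $A\ge1$, $q\ge1$, and $a_j^i\in W^{k,\infty}(B(2))$. If $f\in H^k(B;\Lambda^q)$ and $d'f=0$, there is
$U\in H^k_\loc(B;\Lambda^{q-1})$ with $d'U=f$ and the following properties, for every $R<1$.
\begin{enumerate}[(i)]
\item For all $0\le m\le k$ and all $A$-weights $\eta$,
\[
 \sum_{|\alpha|\le m}\|\eta\,\partial^\alpha U\|_{L^2(B(R))}\le C\sum_{|\alpha|\le m}\|\eta\,\partial^\alpha f\|.
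\]
\item $\DD_0U=f+bU$, for a matrix $b$ with $\|b\|_{W^{k,\infty}(B(R))}\le C$.
\end{enumerate}
The constant $C$ is $k$-admissible, except that it may also depend on $A$ and $R$.
\end{prop}

\begin{proof}
In Steps 1, 3, and 4, $C$ denotes $k$-admissible constants which may depend on $A$, but not on
$\lambda$, $\eta$, or the parameter $\delta\in(0,1]$ introduced below. Let $V_i=\tau^{-1}\partial_i$, and
write $V^\alpha$ for an ordered product of $|\alpha|$ of these vector fields. Put
\[
 |g|_m=\Big(\sum_{|\alpha|\le m}|V^\alpha g|^2\Big)^{1/2},\qquad F=e^{-\varphi}f .
\]
Then $\dd F=0$. Since $V_i\varphi=2y_i$, we have $|F|_m\le C\sum_{|\alpha|\le m}|\partial^\alpha f|$.
We let $P$ run over the list of operators
\[
 \DD,\quad \sqrt{-\delta}\,\partial_1,\ \ldots,\ \sqrt{-\delta}\,\partial_N,\quad \sqrt\delta\,\tau ,
\]
so that $\sum_PP^2=\DD^2+\delta(\tau^2-\Delta)$. Each $P^*-P$ is a bounded matrix, and it is zero unless
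$P=\DD$.

\emph{Step 1: commutators.} Writing $L_j=\sum_lL_j^l\partial_l$, we have
\[
 [V_i,L_j]=\frac{L_j\tau}{\tau}V_i+\sum_l(\partial_iL_j^l)V_l,\qquad
 V_i(L_j\varphi)=\frac{\partial_i\tau}{\tau}L_j\rho+\partial_iL_j\rho,
\]
and similarly for $\Lb_j$. Also $[V_i,\partial_l]=(\partial_l\tau/\tau)V_i$ and
$[V_i,\tau]=\partial_i\tau/\tau$. Thus
\[
 [V_i,P]=\sigma^{-1}\Big(c_0+\sum_lc_lV_l\Big),\qquad \|c_l\|_{W^{k-1,\infty}(B)}\le C\quad(0\le l\le N).
\]
For $|\beta|\le k$ we have $|V^\beta\sigma^{-1}|\le C\sigma^{-1}$. If $\eta$ is an $A$-weight and $\delta$ is so
small that $\sqrt\delta\,|\nabla\eta|\le\eta$, then also $|[P,\eta]|\le C\eta$. For such $\delta$, the Leibniz rule
gives
\begin{equation}\label{E:comm}
 |[P,\eta V^\alpha]g|\le C\sigma^{-1}\eta\,|g|_m,\qquad |\alpha|\le m\le k,\quad g\in H^m_\loc .
\end{equation}

\emph{Step 2: a regularized problem.} Let $\KK$ be the Hilbert space of $\Lambda^q$-valued functions $v$
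with $\tau v,\nabla v\in L^2(B)$. There are cutoffs $\theta\in C_c^\infty(B)$, $0\le\theta\le1$, which exhaust
$B$ and satisfy $|\nabla\theta|\lesssim\sigma^{-1}$. So $C_c^\infty$ is dense in $\KK$. Each $P$ is bounded from
$\KK$ to $L^2$, and \eqref{E:basic} holds on $\KK$. Taking $\lambda$ large, \eqref{E:basic} gives
\[
 \operatorname{Re}\sum_P(Pv,P^*v)\ge\frac12\sum_P\|Pv\|^2\ge\frac\delta2\big(\|\nabla v\|^2+\|\tau v\|^2\big).
\]
By the Lax--Milgram theorem there is $v_\delta\in\KK$ with $\sum_PP^2v_\delta=F$.

We claim that $\tau|v_\delta|_{k+1}\in L^2(B)$. Fix $y_0\in B$, let $\tau_0=\tau(y_0)$, and use the variable
$z=\tau_0(y-y_0)$ on $|z|<1/10$. There $\tau\approx\tau_0$, and the coefficients of $\tau_0^{-1}P$ are bounded in
$W^{k,\infty}$ uniformly in $y_0$. The operator $\tau_0^{-2}\sum_PP^2$ has the scalar principal symbol
$\sum_j|\ip{\xi}{L_j}|^2+\delta|\xi|^2$. It is therefore a scalar elliptic operator in divergence form with
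$W^{k,\infty}$ coefficients, plus lower order terms with $W^{k-1,\infty}$ matrix coefficients. Interior regularity
\cite[Theorems 8.8 and 8.10]{GT}, applied to the components and iterated, bounds the $H^{k+1}$ norm of
$v_\delta$ on $|z|<1/20$ by the $H^1$ norm of $v_\delta$ and the $H^{k-1}$ norm of $\tau_0^{-2}F$ on $|z|<1/10$.
The constant depends on $\delta$ but not on $y_0$. Multiply by $\tau_0$, square, and sum over a cover of $B$
with bounded overlap. This proves the claim. In particular $|Pv_\delta|_k\in L^2$, and
$\eta V^\alpha v_\delta\in\KK$ for $|\alpha|\le k$.

\emph{Step 3: uniform estimates.} Fix $m\le k$ and an $A$-weight $\eta$, let $\delta$ be as in
\eqref{E:comm}, and write $v=v_\delta$. Consider the finite quantities
\[
 X^2=\sum_P\big\|\eta|Pv|_m\big\|^2,\qquad Y=\big\|\sigma^{-1}\eta|v|_m\big\| .
\]
Applying \eqref{E:basic} to $w_\alpha=\eta V^\alpha v$ and using \eqref{E:comm}, we get
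$\lambda^{1/2}Y\le X+CY$. Hence $Y\le2\lambda^{-1/2}X$ for large $\lambda$. Next, the equation gives
\[
 \eta V^\alpha F=\sum_P\Big(P(\eta V^\alpha Pv)-[P,\eta V^\alpha]Pv\Big).
\]
By density we may pair this with $w_\alpha\in\KK$:
\[
 (\eta V^\alpha F,w_\alpha)=\sum_P(\eta V^\alpha Pv,P^*w_\alpha)-\sum_P([P,\eta V^\alpha]Pv,w_\alpha).
\]
By \eqref{E:comm}, the last sum is at most $CXY$ in absolute value, and
$\|P^*w_\alpha-\eta V^\alpha Pv\|\le CY$. Summing over $|\alpha|\le m$ yields
$X^2\le CXY+\|\eta|F|_m\|\,Y$. So if $\lambda$ is a large enough constant of the same type as $C$,
\begin{equation}\label{E:XY}
 Y\le X\le\big\|\eta|F|_m\big\| .
\end{equation}

Use \eqref{E:XY} with $\eta=1$ and $m=k$ to choose a sequence $\delta\to0$ along which $V^\alpha v_\delta$ and
$V^\alpha\DD v_\delta$ converge weakly in $L^2$ for $|\alpha|\le k$. Call the limit of $v_\delta$ again $v$. Then
$\DD^2v=F$. Every $A$-weight satisfies the condition in \eqref{E:comm} once $\delta$ is small. Thus this one $v$
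satisfies
\begin{equation}\label{E:limit}
 \big\|\eta|\DD v|_m\big\|\le\big\|\eta|F|_m\big\|\qquad\text{for all $m\le k$ and all $A$-weights $\eta$.}
\end{equation}

\emph{Step 4: solving the equation.} Let $u=\dd^\dagger v$ and $g=\dd v$. They are the two homogeneous
components of $\DD v$, so they lie in $L^2(B)\cap H^k_\loc(B)$. We have
\[
 \dd^\dagger u=0,\qquad \dd g=0,\qquad h:=\dd^\dagger g=F-\dd u,\qquad \dd h=0 .
\]
We show that $g=0$. Let $\chi=\sigma\theta$, with $\theta$ as in Step 2, so that $|\nabla\chi|\le C$. From
$(h,\dd^*(\chi^2g))=0$ we obtain $\|\chi h\|^2\le C\|\chi h\|\|g\|$. Since $g$ has positive degree,
\eqref{E:basic} applies to $\chi g$:
\[
 \lambda^{1/2}\|\theta g\|\le\|\DD(\chi g)\|\le\|\chi h\|+C\|g\|\le C\|g\|.
\]
Letting $\theta\to1$, we see that $g=0$ provided $\lambda$ was chosen large enough. Hence $\dd u=F$.

Now fix $\lambda$ and set $U=e^\varphi u$. Then $d'U=f$, and (i) follows from \eqref{E:limit}. The equation
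$\dd^\dagger u=0$ gives (ii), with $b=-2\sum_j(\Lb_j\varphi)\iota_j$.
\end{proof}

\subsection{Smooth solutions}\label{S:smooth}
\begin{proof}[Proof of Theorem \ref{T:tech}(ii)]
We may assume $\|f\|_{H^k(B)}=1$. Conditions (I)--(III) survive the replacement of $a_j^i(y)$ by $a_j^i(Ry)$
for $R\le1$. So Proposition \ref{P:sobolev} applies on each $B(R)$; we use it with $\eta=1$. Fix radii
$1>R_0>R_1>\cdots>1/2$. The proposition, with $k+1$ in place of $k$, gives a solution
$U_0\in H^{k+1}(B(R_0))$ whose $H^k$ norm is $\lesssim_{k+1}1$.

Suppose $U_s\in H^{k+1+s}(B(R_s))$ solves $d'U_s=f$. Approximate it in this space by
$\widetilde U\in C^\infty(\overline{B(R_s)})$. Then $f-d'\widetilde U$ is smooth, closed, and as small as we
like in $H^{k+s}(B(R_s))$. Apply the proposition on $B(R_s)$ with $k+2+s$ in place of $k$, and with $m=k+s$.
It gives $W\in H^{k+2+s}(B(R_{s+1}))$ with $d'W=f-d'\widetilde U$, which is small in $H^{k+s}$. Thus
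$U_{s+1}=\widetilde U+W$ is a solution, and we can arrange that
\[
 \|U_{s+1}-U_s\|_{H^{k+s}(B(R_{s+1}))}\le2^{-s}.
\]
The sequence $U_s$ converges in every Sobolev space on $B(1/2)$, and its limit is the desired solution.
\end{proof}

\subsection{Bounded derivatives}\label{S:bounded}
We now pass from $L^2$ to $L^\infty$ without using Sobolev embedding in the Euclidean variables, which
would lose derivatives. Let $X_1,\ldots,X_{2n}$ be the real and imaginary parts of the $L_j$. For
$0<\eps\le1/10$, let $X_a^\eps$ be the mollification of $X_a$ at scale $\eps$. Consider on $B(3/2)$ the list
\[
 Y^\eps=(X_1^\eps,\ldots,X_{2n}^\eps,\ \eps\partial_1,\ldots,\eps\partial_N).
\]

\begin{lemma}\label{L:moll}
The list $Y^\eps$ satisfies the hypotheses of Lemma \ref{L:chart}, with a $0$-admissible $K_0$.
\end{lemma}

\begin{proof}
The vector fields span, and they and their first derivatives are $O(1)$. By duality, it suffices to show
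that $|\ip{\xi}{[Y_a^\eps,Y_b^\eps]}|\lesssim\sum_c|\ip{\xi}{Y_c^\eps}|$ for $\xi\in\R^N$. Brackets involving
$\eps\partial_i$ are $O(\eps)$, so they satisfy this bound. For the others, note that
$X_a^\eps(y)-X_a(z)=O(\eps)$ when $|y-z|\le\eps$. Hence $[X_a^\eps,X_b^\eps]$ differs from the
mollification of $[X_a,X_b]$ by $O(\eps)$. By (I) and (III),
$|\ip{\xi}{[X_a,X_b]}|\lesssim\sum_c|\ip{\xi}{X_c}|$ almost everywhere. So
\[
 |\ip{\xi}{[X_a^\eps,X_b^\eps](y)}|\lesssim\sum_c\sup_{|z-y|\le\eps}|\ip{\xi}{X_c(z)}|+\eps|\xi|
 \lesssim\sum_c|\ip{\xi}{X_c^\eps(y)}|+\eps|\xi| .\qedhere
\]
\end{proof}

Write $d_\eps$, $\BB_\eps(x,r)$, and $\nu_\eps$ for the distance, the balls, and the maximal determinant
attached to $Y^\eps$ in Appendix \ref{S:app}. For $x\in\overline B$ and $r$ below a $0$-admissible bound,
\begin{equation}\label{E:vol}
 |\BB_\eps(x,r)|\approx\nu_\eps(x)r^N,\qquad \nu_\eps\approx\nu_\eps(x)\ \text{ on }\BB_\eps(x,r).
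\end{equation}
Moreover, $\BB_\eps(x,r)$ contains the Euclidean ball of radius $r\eps$ about $x$, and has Euclidean diameter
$O(r)$. If $\eps'\le\eps$, each member of $Y^{\eps'}$ is a combination of the members of $Y^\eps$ with
coefficients $O(1)$. Therefore $d_\eps\lesssim d_{\eps'}$.

\begin{lemma}\label{L:weight}
There are $0$-admissible constants $A\ge1$ and $r_1>0$ with the following property. For each $\eps$ and each
$|x|\le3/4$, we have $\BB_\eps(x,r_1)\subseteq B(7/8)$, and there is an $A$-weight $\eta$ with
\[
 \eta\gtrsim1\ \text{ on }\BB_\eps(x,r_1),\qquad \|\eta\|^2\lesssim\nu_\eps(x).
\]
\end{lemma}

\begin{proof}
Take $r_1$ small enough that the inclusion holds and that \eqref{E:vol} holds for radii up to $3r_1$. Let
$\psi(y)$ be the distance from $x$ to $y$ defined like $d_\eps$, but using only paths in $\overline B$. It is
Lipschitz on $\overline B$, and $|Y_a^\eps\psi|\le1$ almost everywhere. Since $X_a-X_a^\eps=O(\eps)$ and
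$\eps|\nabla\psi|\lesssim1$, we get $|L_j\psi|\lesssim1$. Also $\psi<r_1$ on $\BB_\eps(x,r_1)$.

Let $y\in\overline B$. A maximal $r_1$-separated subset of $\BB_\eps(y,2r_1)\cap\overline B$ has $O(1)$ points,
by \eqref{E:vol}. So this set is covered by $O(1)$ balls of radius $r_1$, whose centers lie in
$\overline B$ and have $\nu_\eps\approx\nu_\eps(y)$. By induction on $s$, the set $\{\psi<sr_1\}$ is covered by at
most $C^s$ balls of radius $r_1$, with centers in $\overline B$ at which $\nu_\eps\le C^s\nu_\eps(x)$. Here $C$ is
$0$-admissible. Hence $|\{\psi<sr_1\}|\lesssim C^{2s}\nu_\eps(x)$. The function $\eta=e^{-A_0\psi}$ has the
required properties when $A_0$ is a large $0$-admissible constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tech}(i)]
Assume $\|f\|_{W^{k,\infty}(B)}=1$. Let $U$ be the solution from Proposition \ref{P:sobolev}, with $A$ as in
Lemma \ref{L:weight}. Set
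\[
 h=(\partial^\alpha U)_{|\alpha|\le k},\qquad g=1+|h| .
\]
We must show that $|h|\lesssim_k1$ on $B(1/2)$. Differentiating the equation in
Proposition \ref{P:sobolev}(ii), we find that the distribution $\DD_0h$, taken componentwise, is a function, and
\begin{equation}\label{E:Dh}
 |\DD_0h|\lesssim_k g\quad\text{on }B(7/8).
\end{equation}

Say that $\mathrm M(p,R)$ holds if there is a $0$-admissible $r>0$ such that
\[
 \avg_{\BB_\eps(x,r)}g^p\lesssim_k1\qquad\text{for all $\eps$ and all $|x|\le R$.}
\]
By \eqref{E:vol}, the same bound then holds for any smaller $0$-admissible radius.
Proposition \ref{P:sobolev}(i) and Lemma \ref{L:weight} give $\mathrm M(2,3/4)$. Define
\[
 \frac1{p_s}=\frac{N-s}{2N},\qquad R_s=\frac34-\frac s{4N},\qquad 0\le s\le N .
\]
Suppose $\mathrm M(p_s,R_s)$ holds for some $s<N$, and write $p=p_s$, $\tilde p=p_{s+1}$, $R=R_s$. We will prove
$\mathrm M(\tilde p,R_{s+1})$ if $\tilde p<\infty$, and $|h|\lesssim_k1$ on $B(R)$ if $\tilde p=\infty$. Since
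$R_{N-1}>1/2$, this will finish the proof.

\emph{Mollification.} Let $r$ be a small $0$-admissible radius. Let $J$ be a standard mollifier at scale $r\eps$,
and put $h_\eps=J*h$. Let $\DD_0^\eps$ be $\DD_0$ with each $X_a$ replaced by $X_a^\eps$. For each $a$,
\[
 X_a^\eps h_\eps(y)-J*(X_ah)(y)
 =\int\big[(X_a^\eps(y)-X_a(z))\cdot\nabla J(y-z)+J(y-z)\dv X_a(z)\big]h(z)\,dz .
\]
Together with \eqref{E:Dh}, this shows that
\[
 |h_\eps(y)|+|\DD_0^\eps h_\eps(y)|+\eps|\nabla h_\eps(y)|\lesssim_k\avg_{|z-y|<r\eps}g(z).
\]
Let $|x|\le R$. By Jensen's inequality and $\mathrm M(p,R)$, the integral over $\BB_\eps(x,r)$ of the $p$th power of
the right side is
\[
 \le\int_{\BB_\eps(x,2r)}g^p\lesssim_k\nu_\eps(x).
\]

\emph{Scaling.} Let $\Phi_x$ be the map of Lemma \ref{L:chart} for $Y^\eps$. Put $H=h_\eps\circ\Phi_x$, and let $Q$ be
the pullback of the operator $(\DD_0^\eps,\eps\nabla)$. Since $|\det d\Phi_x|\approx\nu_\eps(x)$,
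\[
 \|H\|_{L^p(B(r))}+\|QH\|_{L^p(B(r))}\lesssim_k1 .
\]
On $B(r)$, the coefficients of $Q$ are within $O(r)$ of those of a constant coefficient operator $Q_0$. In the
notation of Lemma \ref{L:chart}(iii), its symbol satisfies
\[
 Q_0(\xi)^*Q_0(\xi)=\sum_a\ip{\xi}{\widehat Y_a}^2I\ge|\xi|^2I ,
\]
and its coefficients are $O(1)$. Mikhlin's multiplier theorem gives $\|\nabla G\|_{L^p}\lesssim\|Q_0G\|_{L^p}$
for $G\in C_c^\infty$. For small $r$ it follows that $\|\nabla G\|_{L^p}\lesssim\|QG\|_{L^p}$ when $G$ is supported in
$B(r)$. Take $G$ to be $H$ times a cutoff. Since $1/\tilde p>1/p-1/N$, Sobolev's inequality gives
$\|H\|_{L^{\tilde p}(B(r/2))}\lesssim_k1$.

If $\tilde p=\infty$, then $|h_\eps(x)|\lesssim_k1$ for all $|x|\le R$, and we let $\eps\to0$. Otherwise, for any
sufficiently small $0$-admissible $r'$ we have shown that
\begin{equation}\label{E:gain}
 \avg_{\BB_\eps(x,r')}|h_\eps|^{\tilde p}\lesssim_k1\qquad\text{for all $\eps$ and all $|x|\le R$.}
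\end{equation}

\emph{Removing the mollification.} Let $|x|\le R_{s+1}$, $\Omega=\BB_\eps(x,r')$, and $\eps'\le\eps$. Put
$\Omega^*=\bigcup_{z\in\Omega}\BB_{\eps'}(z,r')$. Since $d_\eps\lesssim d_{\eps'}$, the set $\Omega^*$ lies in a
$d_\eps$-ball about $x$ of radius $O(r')$. Hence $\Omega^*\subseteq B(R)$ and $|\Omega^*|\lesssim|\Omega|$, if $r'$ is
small. By \eqref{E:vol}, $|\BB_{\eps'}(y,r')|\approx|\BB_{\eps'}(z,r')|$ whenever $d_{\eps'}(y,z)<r'$. So Fubini's
theorem and \eqref{E:gain}, applied with $\eps'$, give
\[
 \int_\Omega|h_{\eps'}|^{\tilde p}\lesssim\int_{\Omega^*}\Big(\avg_{\BB_{\eps'}(y,r')}|h_{\eps'}|^{\tilde p}\Big)dy
 \lesssim_k|\Omega| .
\]
Letting $\eps'\to0$ and using Fatou's lemma, we obtain $\mathrm M(\tilde p,R_{s+1})$.
\end{proof}

\section{Proof of the Main Result}\label{S:proof}
\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume $n\ge1$. Take the coordinates and the frame of Lemma \ref{L:frame}. For small $\kappa>0$, dilate the
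coordinates by $1/\kappa$. In the new coordinates $\LL$ has the frame
\[
 L_j^\kappa=\partial_j+\sum_{i>n}a_j^i(\kappa y)\,\partial_i\qquad\text{on }B(2).
\]
These vector fields commute, the gradients of their coefficients are $O(\kappa)$, and
$[L_j^\kappa,\overline{L_l^\kappa}](y)=\kappa[L_j,\Lb_l](\kappa y)$. By \eqref{E:normal}, conditions (I)--(III) hold
for all small $\kappa$. Each finite Sobolev norm $W^{m,\infty}$, $m\le k$, of the coefficients stays bounded as
$\kappa\to0$. So Theorem \ref{T:tech} applies with constants independent of $\kappa$. Any germ at $\zeta$ is defined on
$\overline B$ once $\kappa$ is small, and this proves (ii).

For (i), consider for $i>n$ the linear functions $z_i=y_i-\sum_{j\le n}a_j^i(0)y_j$. They satisfy
\[
 L_j^\kappa z_i=a_j^i(\kappa y)-a_j^i(0).
\]
Thus the closed forms $d'z_i$ are $O(\kappa)$ in $W^{m,\infty}(B)$ for each finite $m\le k$. Solve $d'U_i=d'z_i$ on
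$B(1/2)$. If $k<\infty$, use Theorem \ref{T:tech}(i). If $k=\infty$, use Theorem \ref{T:tech}(ii) with a Sobolev index
greater than $1+N/2$. In either case $U_i\in W^{k,\infty}$ and $\|\nabla U_i\|_{L^\infty(B(1/2))}=O(\kappa)$. The
functions $z_i-U_i$ are first integrals, and
\[
 \big(\partial_l(z_i-U_i)\big)_{i,l>n}=I+O(\kappa).
\]
For small $\kappa$ the determinant of this matrix is bounded away from zero.
\end{proof}

\section{Optimality}\label{S:sharp}
\begin{rmk}\label{R:nogain}
For finite $k$, the first integrals in Theorem \ref{T:main} cannot in general be taken in $C^k$. The reason is the
same as for the real Frobenius theorem (compare \cite[Example 4.5]{Gong}). Let $a\in W^{k,\infty}(\R)$ be real and not
$C^k$ near $0$, and let $L=\partial_t+a(x)\partial_y$ on $\R^3$. Two independent $C^k$ first integrals near $0$ would
give a real $C^k$ first integral $F$ with $\partial_yF(0)\ne0$. Then $F(t,x,0)=F(0,x,-ta(x))$. Fixing a small $t\ne0$
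and using the implicit function theorem, we would get $a\in C^k$ near $0$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
We use coordinates $(x,t_1,t_2)\in(-1,1)^3$. Fix $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1$ and $\psi=1$ on
$[-1/2,1/2]$. For $m\ge3$ let $\eps_m=2^{-m}$. The slabs $S_m=\{|x-4\eps_m|<\eps_m\}$ have disjoint closures. With
$A_m>0$ to be chosen, define on $S_m$
\[
 \alpha_m(x)=A_m\psi(x/\eps_m-4),\qquad p_m=t_1^2+\eps_mt_2,\qquad z_m=x+i\alpha_m(x)p_m .
\]
Consider the rectangles in $\C$
\begin{align*}
 K_m&=\{|\operatorname{Re}z-4\eps_m|\le\eps_m/4,\ \ 2\eps_mA_m\le\operatorname{Im}z\le3\eps_mA_m\},\\
 Q_m&=\{|\operatorname{Re}z-4\eps_m|<\eps_m/2,\ \ 0<\operatorname{Im}z<4\eps_mA_m\}.
\end{align*}
Let $\mu_m\ge0$ be a smooth function supported in $K_m$ and not identically zero. Where $z_m\in K_m$, we have
$\alpha_m=A_m$ and $t_1^2\ge\eps_m$. So
\[
 \theta=dz_m+\mathbf 1_{\{t_1>0\}}\,\mu_m(z_m)\,d\overline{z_m}
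\]
is a smooth form on $S_m$, equal to $dx$ near the two faces $|x-4\eps_m|=\eps_m$. Set $\theta=dx$ outside the slabs.
We choose $A_m$, and then $\mu_m$, so small that $\|\theta-dx\|_{C^m(S_m)}\le4^{-m}$. Then $\theta$ is smooth on the
whole cube. On $S_m$ it is locally the pullback of a one-form on $\C$, so $\theta\wedge d\theta=0$ everywhere. Thus
$\ker\theta$ is formally integrable, with a frame $L_j=\partial_{t_j}+a_j\partial_x$, $j=1,2$.

\emph{The bracket condition.} We also require $A_m$ to be so small that $\omega(s)\ge s/\eps_m$ for $0\le s\le A_m$.
If $\mu_m$ is replaced by zero, then on $S_m$
\[
 a_j=\frac{-i\alpha_m\partial_{t_j}p_m}{1+i\alpha_m'p_m}.
\]
Consequently, with $C$ independent of $m$,
\[
 |a_j|+|\nabla_ta_j|\le C\alpha_m,\qquad |\partial_xa_j|\le C,\qquad |\operatorname{Im}a_2|\ge\eps_m\alpha_m/2 .
\]
The perturbation by $\mu_m$ takes place where $\alpha_m=A_m$. For small enough $\mu_m$ these bounds therefore persist,
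with $2C$ in place of $C$ and $1/4$ in place of $1/2$. It follows that $[L_j,\Lb_l]=O(\alpha_m)\,\partial_x$ on $S_m$.
Given a unit covector $\xi$, put $s=\eps_m\alpha_m|\xi_x|/4$. Then $s\le A_m$ and
$s\le|\operatorname{Im}\ip{\xi}{L_2}|$. Hence
\[
 |\ip{\xi}{[L_j,\Lb_l]}|\le C's/\eps_m\le C'\omega(s)\le C'\omega\big(|\ip{\xi}{L_1}|+|\ip{\xi}{L_2}|\big).
\]
Outside the slabs the brackets vanish.

\emph{First integrals.} Let $u$ be a $C^1$ solution near $0$ with $du(0)\ne0$. Since $du$ is a multiple of $\theta$, we
may normalize so that $\partial_xu(0)=1$. For large $m$ define, on $\overline{Q_m}$,
\[
 u^\pm(x+iy)=u\big(x,\pm(y/A_m)^{1/2},0\big).
\]
The points at which $u$ is evaluated tend to $0$ as $m\to\infty$, and at these points $z_m=x+iy$. Using again that
$du$ is a multiple of $\theta$, we find that on $Q_m$
\[
 \partial_{\bar z}u^-=0,\qquad \partial_{\bar z}u^+=\frac{\mu_m}{1+\mu_m}\,\partial_xu .
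\]
So $u^+-u^-$ is holomorphic on the connected set $Q_m\setminus K_m$, and it vanishes on the bottom edge of $Q_m$. By
the reflection principle it vanishes on $Q_m\setminus K_m$. Therefore
\[
 0=\int_{Q_m}\partial_{\bar z}(u^+-u^-)=\int_{Q_m}\frac{\mu_m}{1+\mu_m}\,\partial_xu .
\]
This is impossible, because $\operatorname{Re}\partial_xu>0$ near $0$.
\end{proof}

\begin{rmk}
This structure is elliptic on each open set $\{\alpha_m>0\}$. Elsewhere it is the complexified tangent bundle of the
planes $x=\mathrm{const}$. So $\LL+\LLb$ is tangent to a singular foliation, and $\LL$ is elliptic on every leaf. This
pointwise form of Nirenberg's hypothesis is therefore not enough: the uniformity in \eqref{E:normal} is essential.
\end{rmk}

\appendix
\section{Scaling Maps}\label{S:app}
The next lemma is a form of the ball-box theorem; compare \cite{NSW,TW,Str11,SS,MM}. We include a proof because we need
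constants which involve no derivatives of the structure coefficients.

Let $Y_1,\ldots,Y_P$ be smooth real vector fields on $B(3/2)$ which span the tangent space at every point. Let
$d(x,y)$ be the infimum of $\int_0^1|b(s)|\,ds$ over the paths in $B(3/2)$ from $x$ to $y$ whose velocity is
$\sum_ab_a(s)Y_a$. Let $\BB(x,r)$ be the associated balls. For an $N$-tuple $I$ of indices put
$\Delta_I=\det(Y_{I_1},\ldots,Y_{I_N})$, and let $\nu=\max_I|\Delta_I|$.

\begin{lemma}\label{L:chart}
Suppose $|Y_a|,|\nabla Y_a|\le K_0$, and $[Y_a,Y_b]=\sum_ec_{ab}^eY_e$ with $|c_{ab}^e|\le K_0$. There are $r_0>0$ and
$C\ge1$ such that, for each $x\in\overline B$, there is a diffeomorphism $\Phi_x$ from $B(r_0)$ onto an open subset of
$B(3/2)$ with $\Phi_x(0)=x$ and:
\begin{enumerate}[(i)]
\item $\BB(x,r/C)\subseteq\Phi_x(B(r))\subseteq\BB(x,r)$ for $0<r\le r_0$;
\item $|\det d\Phi_x|\approx\nu\circ\Phi_x\approx\nu(x)$;
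\item $\Phi_x^*Y_a(t)=\widehat Y_a+O(|t|)$, where the $\widehat Y_a$ are constant vector fields of size $O(1)$, among
which are $\partial_{t_1},\ldots,\partial_{t_N}$.
\end{enumerate}
In particular, $|\BB(x,r)|\approx\nu(x)r^N$ for $r\le r_0/C$. Here and in the proof, all constants depend only on $N$,
$P$, and $K_0$.
\end{lemma}

\begin{proof}
Reorder the vector fields so that $|\Delta_{I_0}(x)|=\nu(x)$ for $I_0=(1,\ldots,N)$. For small $t\in\R^N$ put
\[
 t\cdot Y=\sum_{j\le N}t_jY_j,\qquad \Phi(t)=e^{t\cdot Y}x .
\]
The identity
\[
 Y_a\Delta_I=(\dv Y_a)\Delta_I+\sum_i\det\big(Y_{I_1},\ldots,[Y_a,Y_{I_i}],\ldots,Y_{I_N}\big)
\]
shows that $|Y_a\Delta_I|\lesssim\nu$. By Gronwall's inequality, $\nu(\Phi(t))\approx\nu(x)$ and
$\Delta_I(\Phi(t))=\Delta_I(x)+O(|t|\nu(x))$. So $Y_1,\ldots,Y_N$ are independent at $\Phi(t)$. By Cramer's rule,
\begin{equation}\label{E:cramer}
 Y_a=\sum_{j\le N}\big(\beta_a^j+O(|t|)\big)Y_j\quad\text{at }\Phi(t),
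\end{equation}
with constants $|\beta_a^j|\le1$, and $\beta_a^j=\delta_a^j$ for $a\le N$.

Fix $t$. Let $T_a(s)$ be the value at $\Phi(t)$ of the pushforward of $Y_a$ by $e^{(1-s)t\cdot Y}$. Then
\[
 \partial_{t_j}\Phi(t)=\int_0^1T_j(s)\,ds,\qquad T_a(1)=Y_a(\Phi(t)).
\]
The derivative $T_a'(s)$ is the corresponding pushforward of $[t\cdot Y,Y_a]$, so it is a combination of the $T_e(s)$
with coefficients $O(|t|)$. Taking the $c_{ab}^e$ of least Euclidean norm, we may assume that these coefficients are
continuous. Gronwall's inequality and \eqref{E:cramer} now give
\[
 \partial_{t_j}\Phi=\sum_{i\le N}\big(\delta_j^i+O(|t|)\big)Y_i\circ\Phi .
\]
Thus $\Phi$ is a local diffeomorphism on a ball of uniform radius. It satisfies (ii), and it satisfies (iii) with
$\widehat Y_a=\sum_j\beta_a^j\partial_{t_j}$. The second inclusion in (i) is immediate. For the first, note that the
vector fields $\Phi^*Y_a$ are $O(1)$. So a path from $x$ with controls $b$ lifts through $\Phi$ to a path from $0$ of
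Euclidean length $O(\int|b|)$, as long as $\int|b|$ is small.

It remains to prove that $\Phi$ is injective on $B(r_0)$ for a small uniform $r_0$. Suppose
$\Phi(t')=\Phi(t'')=y$ with $t',t''\in B(r_0)$. For $|w|\le4r_0$ let $\Psi(w)=e^{\Phi^*(w\cdot Y)}t'$. By (iii),
$|\Psi(w)-t'-w|\le|w|/2$ if $r_0$ is small. So $w\mapsto w+t''-\Psi(w)$ maps the closed ball $|w|\le4r_0$ into itself.
Brouwer's theorem gives $w$ with $\Psi(w)=t''$. Hence $c(s)=e^{sw\cdot Y}y$ is a closed curve of period one. Its
velocity has mean zero, so
\[
 \sup|c'|\le\sup|c''|\lesssim r_0\sup|c'| .
\]
For small $r_0$ this forces $c'=0$, that is, $w\cdot Y(y)=0$. Thus $w=0$ and $t'=t''$.
\end{proof}

\medskip
\noindent\textit{MSC 2020: 58A30, 35N10 (Primary), 32V30, 53C17 (Secondary).}

\end{document}
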